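\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\nil}{{\rm nil}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Spec}{{\rm Spec}\,}
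\newcommand{\FM}{{\rm FM}}

\begin{document}

\title[Nori's group scheme and morphisms to curves]{Nori's fundamental group scheme and morphisms to curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Over an algebraically closed field of positive characteristic, a smooth projective variety maps separably onto a given curve of genus at least $2$ if and only if there is an open homomorphism between their Nori fundamental group schemes. For the largest quotient with trigonalizable identity component, such morphisms correspond bijectively to conjugacy classes of open homomorphisms. This is the Hom-form of Grothendieck's anabelian conjecture, without a Galois action.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a smooth projective connected variety over $k$ with a point $x\in X(k)$. Nori's fundamental group scheme $\pi^N(X,x)$ (\cite{N1}, \cite{N2}) is the Tannaka group of the category $\sC^N(X)$ of essentially finite bundles. It is profinite, and its group of components is Grothendieck's $\pi_1(X,x)$. Esnault, Hai and Sun \cite{EHS} described the representations of its identity component. They also showed that for a curve of genus $\ge 2$ it is not the product of its \'etale and local quotients. We show here that this additional structure determines the morphisms to such a curve.

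Let $Y$ be a smooth projective curve of genus $\ge2$. Denote by $\pi^\tr(Y,y)$ the largest quotient of $\pi^N(Y,y)$ with trigonalizable identity component. Its representations are the bundles which, on some finite \'etale cover, are successive extensions of torsion line bundles. It dominates the \'etale, the abelian and the unipotent quotient. Our main theorem (Theorem \ref{main}) says that $f\mapsto f_*$ is a \emph{bijection}
\begin{equation}\label{bij}
\left\{\begin{matrix}\text{separable dominant}\\ \text{morphisms } X\to Y\end{matrix}\right\}
\longrightarrow
\left\{\begin{matrix}\text{open homomorphisms}\\ \pi^N(X,x)\to\pi^\tr(Y,y)\end{matrix}\right\}\Big/\text{conjugation}.
\end{equation}
In particular, $X$ maps separably onto $Y$ if and only if there is an open homomorphism $\pi^N(X,x)\to\pi^N(Y,y)$ (Corollary \ref{cor}). Much less than openness is needed. A homomorphism to $\pi^\tr(Y,y)$ comes from a morphism as soon as a single additive character of $\pi^\tr(Y,y)^0$ remains non-trivial on $\pi^N(X,x)^0$. We do not know whether \eqref{bij} stays bijective when $\pi^\tr$ is replaced by $\pi^N$ (see Remarks \ref{final}).

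The model for \eqref{bij} is Mochizuki's theorem \cite{Mo} on hyperbolic curves over sub-$p$-adic fields, where the rigidity comes from the Galois group of the ground field. Over $\bar{\mathbb F}_p$, Tamagawa \cite{T}, following Raynaud and Pop--Sa\"{\i}di, used Raynaud's theta divisor to show that $\pi_1$ determines a hyperbolic curve up to finitely many possibilities. The analogue of \eqref{bij} for $\pi_1$ is however false (Remarks \ref{final}). Over $\mathbb C$, the theorem of Siu and Beauville \cite{Be} detects from $\pi_1$ the existence of a map onto some hyperbolic curve, but it cannot detect the moduli of that curve. That Nori's group scheme should have stronger anabelian properties than $\pi_1$ was suggested by Zhang \cite{Z}. See \cite{RTZ} for the case of fields, and \cite{HdS} for the action of $\pi_1$ on the identity component in the case of curves.

The proof has three steps. Suppose first that $X$ is a curve. A homomorphism $\alpha$ yields a map $\varphi$ between the torsion subgroup schemes of the Jacobians, and the main point is that $\varphi$ is algebraic. For this we use the cohomology of $Y\times Y$ relative to the diagonal, with coefficients in $P\boxtimes P^{-1}$ for $P\in \Pic^0(Y)$ (Section 3). This is the length two case of Beilinson's description of iterated integrals \cite[\S3]{DG}, and its role recalls the pointed Torelli theorem of Hain and Pulte \cite{Ha}, \cite{Pu}. For generic $P$ its Frobenius-nilpotent part is constant, so $\alpha$ is algebraic there. The projection onto this part depends on a choice of Frobenius root of $P$. By varying the root we obtain algebraicity on a piece which is not nilpotent. The Fourier--Mukai theory of Hacon--Patakfalvi and Baudin, recalled in Appendix A, then produces a morphism $f$ (Section 4).

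The second step shows that $\alpha=f_*$ (Section 5). We bound the power of Frobenius needed to kill their difference on a bundle, and we construct Frobenius roots of arbitrary depth without increasing this bound. The third step passes to higher dimension by a Lefschetz theorem (Section 6).

\section{The category of virtually triangular bundles}

Varieties and curves are smooth, projective and connected over $k$, and carry a base point which we omit from the notation. A \emph{cover} is a pointed connected finite \'etale Galois cover. Throughout, $Y$ is a curve of genus $\ge 2$, $J=\Pic^0(Y)$, and $\iota:Y\to\hat J$ is the Albanese embedding with $\iota(y)=0$.

A profinite $k$-group scheme $G$ is the semi-direct product $G^0\rtimes G_{\rm red}$. The open normal subgroups of $\pi^N(X)$ are the groups $\pi^N(X')$ of the covers $X'\to X$ (\cite[Theorem 2.10]{EHS}). A homomorphism is \emph{open} if its image is an open subgroup scheme. Conjugation always means conjugation by a $k$-point. The fiber functors at two points are isomorphic, so $f_*$ is defined up to conjugation for any morphism $f$.

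We write $F$ for Frobenius. On a family $Z\times T$ with parameter scheme $T$, it acts on the factor $Z$ only. Since $k$ is perfect, the Frobenius twists of $Z$ are isomorphic to $Z$ as schemes, and we suppress them. For an abelian variety $A$, the Verschiebung $V:A\to A$ is the dual of $F:\hat A\to\hat A$. It is finite and flat, and with our convention it agrees with multiplication by $p$ on the underlying space. The space $H^1(Z,\sO_Z)=\Hom(\pi^N(Z),\G_a)$ is the sum of its $F$-nilpotent part $H^1(Z,\sO_Z)_\nil$ and of a part spanned by Artin--Schreier classes.

\begin{defn}
A bundle on $Y$ is \emph{virtually triangular} if its pull-back to some cover is a successive extension of line bundles of finite order. These bundles form the category $\sC^\tr(Y)$.
\end{defn}

\begin{lem}\label{cat}
\begin{itemize}
\item[1)] $\sC^\tr(Y)$ is a rigid tensor subcategory of $\sC^N(Y)$, closed under subquotients and extensions. For $W$ in $\sC^\tr(Y)$ and $m\gg0$, the bundle $F^{m*}W$ is trivial on a cover.
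\item[2)] Let $\Pi=\pi^\tr(Y)$ be its Tannaka group. The open normal subgroups of $\Pi$ are the groups $\pi^\tr(Y')$ of the covers $Y'\to Y$.
\item[3)] The natural maps $H^i(\Pi,W_y)\to H^i(Y,W)$ are isomorphisms. The same holds for representations of $\Pi\times\Pi$ and the associated bundles on $Y\times Y$.
\end{itemize}
\end{lem}

\begin{proof}
1) On a suitable cover the line bundles have $p$-power order, so $F^{m*}W$ becomes unipotent for $m\gg0$. By the decomposition of $H^1(\sO)$ and induction on the rank, a unipotent bundle is trivialized by a cover and a power of $F$. Hence $W$ is essentially finite (\cite[Proposition 2.3]{BH}). So $\sC^\tr(Y)$ consists of the representations of $\pi^N(Y)$ which are successive extensions of characters on an open subgroup. The remaining assertions follow from this description and from the definition.

2) This follows from the statement for $\pi^N$, because direct and inverse image along a cover preserve virtually triangular bundles.

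3) The maps are bijective for $i=0$. A class in $H^1(Y,W)$ dies in the extension which it defines, and this extension lies in $\sC^\tr(Y)$. So $H^*(Y,-)$ is effaceable on representations of $\Pi$, which gives the first claim. By the K\"unneth formula the second claim holds for the regular representation. It follows in general by taking injective resolutions.
\end{proof}

Let $\alpha:\pi^N(X)\to\pi^\tr(Y)$ be a homomorphism. For a cover $Y'\to Y$ we denote by $X'\to X$ the cover with $\pi^N(X')=\alpha^{-1}(\pi^\tr(Y'))$, and by $\alpha'$ the restriction of $\alpha$ to this subgroup.

\begin{defn}
We call $\alpha$ \emph{non-degenerate} if there is a homomorphism $u:\pi^\tr(Y)^0\to\G_a$ such that $u\circ\alpha$ is non-trivial on $\pi^N(X)^0$.
\end{defn}

\begin{lem}\label{nondeg}
An open homomorphism is non-degenerate. If $\alpha$ is non-degenerate, then $\alpha'^*:H^1(Y',\sO)_\nil\to H^1(X',\sO)_\nil$ is non-zero for all sufficiently large covers $Y'$.
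\end{lem}

\begin{proof}
By Raynaud \cite[Th\'eor\`eme 2]{R2}, $Y$ has a cover $Y'$ which is not ordinary. Then $\pi^\tr(Y')$ has a quotient $\alpha_p\subset \G_a$, and so has its identity component $\pi^\tr(Y)^0$. An open homomorphism is surjective on identity components, which proves the first claim.

Since $\pi^\tr(Y)^0$ is the intersection of the $\pi^\tr(Y')$, any $u$ extends to a class in $H^1(Y',\sO)$ for $Y'$ large. Artin--Schreier classes vanish on the identity component, so we may take this class to be nilpotent. The second claim follows.
\end{proof}

Let $\sP$ be the Poincar\'e bundle. For a field $k'\supset k$ and a sheaf $\sF$ of finite length on $J_{k'}$, set $H(\sF)=\pr_*(\sP\otimes\sF)$, a bundle on $\hat J_{k'}$. We call $\iota^*H(\sF)$ a \emph{homogeneous} bundle, and we call the support of $\sF$ its \emph{support}. Homogeneous bundles are stable under tensor products and duals, which add and negate the supports. By \cite[(3.4)]{Mu},
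\begin{equation}\label{mukai}
F^*H(\sF)\cong H(V_*\sF),\qquad F_*H(\sF)\cong H(V^*\sF).
\end{equation}

The bundle $\iota^*H(\sO_{J[m]})$ lies in $\sC^\tr(Y)$. So the Poincar\'e bundle on $Y\times J[m]$ comes from a family of characters $\chi:\Pi\times J[m]\to\G_m$. Composing with $\alpha$ gives a family of line bundles on $X$, multiplicative in the parameter. We obtain compatible homomorphisms of group schemes
\begin{equation}\label{phi}
\varphi:J[m]\to\Pic(X),\qquad m\ge1.
\end{equation}
Their differential at the origin, for $p\mid m$, is $\alpha^*:H^1(Y,\sO)\to H^1(X,\sO)$. We write $\varphi'$ for the maps attached to $\alpha'$.

\section{Frobenius on the square of a curve relative to the diagonal}

This section contains the geometry needed later and does not involve $\alpha$. We assume here that $Y$ is not hyperelliptic.

Let $A$ be an abelian variety with function field $K$, and put $\sigma=V^*:K\to K$. For a curve $Z$ and a non-constant pointed morphism $a_Z:Z\to\hat A$, define
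$$d_Z:Z\times Z\to\hat A,\quad (z,z')\mapsto a_Z(z)-a_Z(z'),$$
and let $\Sigma_Z$ be its image. The line bundle $\sL=(d_Z\times1)^*\sP$ on $Z\times Z\times A$ is trivial along the diagonal $\Delta$. Set
$$\sE_Z=R^2\pr_{A*}(\sL(-\Delta)).$$
As a top direct image, $\sE_Z$ commutes with base change. The Frobenius of $Z\times Z$ induces $\theta:\sE_Z\to V^*\sE_Z$, so $\sE_Z$ is a $V$-module in the sense of Appendix A. Let $E_Z$ be its generic fiber, with the induced map $\theta:E_Z\to\sigma^*E_Z$. The generic point of $A$ defines a non-trivial line bundle $P$ of degree $0$ on $Z_K$. Hence there is an exact sequence, compatible with $\theta$,
\begin{equation}\label{seq}
0\to H^1(Z,\sO)\otimes_kK\to E_Z\to H^1(P)\otimes_KH^1(P^{-1})\to0.
\end{equation}

For $Z=Y$ we always take $a_Y$ to be $\iota$ followed by an embedding of abelian varieties $\hat J\subset\hat A$. Then $\sE_Y$ is a pull-back under the surjection $A\to J$. Raynaud's theorem \cite[Th\'eor\`eme 4.1.1]{R1} says that $F:H^1(P)\to H^1(F^*P)$ is bijective for the generic point $P$ of $J$. Therefore
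\begin{equation}\label{raynaud}
\text{for $Z=Y$, the map $\theta$ is bijective on the last term of \eqref{seq}.}
\end{equation}

\begin{lem}\label{diff}
\begin{itemize}
\item[1)] The map $d_Y$ contracts $\Delta$ to $0$ and induces an isomorphism $(Y\times Y)\setminus\Delta\to\Sigma_Y\setminus\{0\}$.
\item[2)] Let $f_1,f_2:X\to Y$ be non-constant, with $f_1^*=\pm f_2^*$ on $J$. Then the sign is $+$ and $f_1=f_2$.
\end{itemize}
\end{lem}

\begin{proof}
1) Off $\Delta$, the map $d_Y$ is injective because $Y$ has no pencil of degree $2$. It is unramified there because the canonical map is injective. It is also proper over $\hat A\setminus\{0\}$.

2) We have $d_Y(f_1z,f_1z')=\pm d_Y(f_2z,f_2z')$. By 1), for general $z,z'$ the pair $(f_1z,f_1z')$ is $(f_2z,f_2z')$ or $(f_2z',f_2z)$, according to the sign. The second case is impossible.
\end{proof}

The next lemma says that the Frobenius roots of a line bundle, taken together, account for all of its relative cohomology.

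\begin{lem}\label{roots}
Take $A=J$, and let $n\ge1$.
\begin{itemize}
\item[1)] Let $k'\supset k$ be a field, $b\in J(k')$, and let $T$ be the finite $k'$-scheme $V^{-n}(b)$. Denote by $\sL_T$ the direct image on $(Y\times Y)_{k'}$ of $\sL|_{Y\times Y\times T}$. There is a linear form $\ell:\sO(T)\to k'$ such that
$$\sL_T(-\Delta)\xrightarrow{F^n}F^n_*(\sL_b(-\Delta))\otimes_{k'}\sO(T)\xrightarrow{\ \ell\ }F^n_*(\sL_b(-\Delta))$$
is surjective outside $\Delta$.
\item[2)] The image of $\theta^n:E_Y\to\sigma^{n*}E_Y$ is not contained in $\sigma^{n*}E'$ for any proper subspace $E'\subset E_Y$.
\end{itemize}
\end{lem}

\begin{proof}
1) By \eqref{mukai} there is an isomorphism $H(\sO_T)\to F^n_*\sP_b$. Its adjoint $\sP_b\otimes\sO(T)\to\sP_b$ is given by a linear form $\ell$. Now pull back by $d_Y$. The natural map $d_Y^*F^n_*\sP_b\to F^n_*d_Y^*\sP_b$ is surjective wherever $d_Y$ is an immersion.

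2) Apply 1) to the generic point $b$, so that $\sO(T)$ is the field extension $\sigma^n:K\to K$. A generically surjective map of coherent sheaves on a surface is surjective on $H^2$. So $(1\otimes\ell)\circ\theta^n:E_Y\to E_Y$ is surjective, while $1\otimes\ell$ maps $\sigma^{n*}E'$ into $E'$.
\end{proof}

\begin{lem}\label{simple}
Every non-zero Cartier submodule of $d_{Y*}(\omega_{Y\times Y}(\Delta))$ contains $d_{Y*}\omega_{Y\times Y}$.
\end{lem}

\begin{proof}
Both sheaves are torsion free on $\Sigma_Y$, and they agree outside $0$. So it suffices to show that a non-zero Cartier submodule $\sM\subset d_{Y*}\omega_{Y\times Y}$ is everything. The canonical sheaf of a smooth connected $k$-scheme is a simple Cartier module. By Lemma \ref{diff}, the quotient by $\sM$ is therefore supported at $0$. By local duality, its Matlis dual is a finite dimensional $F$-stable subspace of
$$H^2_\Delta(Y\times Y,\sO)=\varinjlim_m H^1(\sO(m\Delta)/\sO).$$
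This space is filtered by the order of the pole, with graded pieces $H^1(Y,\omega_Y^{-m})$ for $m\ge1$. Frobenius induces on them the maps $H^1(\omega_Y^{-m})\to H^1(\omega_Y^{-pm})$. These are injective, because
$$H^0\big((F_*\sO_Y/\sO_Y)\otimes\omega_Y^{-m}\big)\subset H^0(\omega_Y^{1-pm})=0.$$
So $F$ multiplies the order of every non-zero class by $p$, and a finite dimensional $F$-stable subspace is zero.
\end{proof}

\begin{prop}\label{support}
Let $X$ be a second curve, with a non-constant pointed morphism $a_X:X\to\hat A$. Suppose that a non-nilpotent quotient $G$ of $\sigma^{n*}E_Y$ embeds into a quotient $G'$ of $\sigma^{n*}E_X$, all maps being compatible with $\theta$. Then $\Sigma_Y=\Sigma_X$.
\end{prop}

\begin{proof}
The map $\theta^n:\sE_Z\to V^{n*}\sE_Z$ is an isomorphism of crystals. By Theorem \ref{FM} and Lemma \ref{ident}, a non-nilpotent quotient of $V^{n*}\sE_Y$ corresponds to a non-zero subcrystal of $d_{Y*}(\omega_{Y\times Y}(\Delta))$. By Lemma \ref{simple} it then has the crystal $R^2\pr_{A*}\sL$ as a quotient. The latter is not nilpotent at the generic point, by \eqref{raynaud}. In particular, every torsion quotient of $V^{n*}\sE_Y$ is nilpotent.

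Let $\sG\subset G$ and $\sG'\subset G'$ be the images of $V^{n*}\sE_Y$ and $V^{n*}\sE_X$. Since $V$ is flat, $\sG\cap\sG'$ is a $V$-module. The quotient $\sG/(\sG\cap\sG')$ is torsion, hence nilpotent. Thus the crystal $\sG$ is a subquotient of $\sE_X$. As $\sG$ is not nilpotent, we conclude from the first paragraph that the Cartier crystal $d_{Y*}\omega_{Y\times Y}$ is a subquotient of $d_{X*}(\omega_{X\times X}(\Delta))$.

It is therefore nilpotent outside $\Sigma_X$. It is not nilpotent at the generic point of the surface $\Sigma_Y$. Hence $\Sigma_Y\subset\Sigma_X$, and equality holds since $\Sigma_X$ is irreducible of dimension $\le2$.
\end{proof}

\section{A non-degenerate homomorphism is geometric on the \'etale part}

In this section and the next, $X$ is a curve and $J_X=\Pic^0(X)$. We construct the morphism attached to $\alpha$.

\begin{thm}\label{etale}
Let $\alpha:\pi^N(X)\to\pi^\tr(Y)$ be non-degenerate. There is a non-constant $f:X\to Y$ such that, after moving $y$ to $f(x)$ and conjugating $\alpha$, the following holds.
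\begin{itemize}
\item[1)] The maps $\alpha$ and $f_*$ agree on the \'etale quotients.
\item[2)] For all sufficiently large covers $Y'$, the curve $Y'$ is not hyperelliptic, and $\varphi'=f'^*$ for the pointed lift $f':X'\to Y'$ of $f$.
\end{itemize}
\end{thm}

It rests on the following algebraicity statement.

\begin{thm}\label{jac}
Assume that $Y$ is not hyperelliptic and that $\alpha^*$ is non-zero on $H^1(Y,\sO)_\nil$. Then there are a non-constant $f:X\to Y$ and a sign such that $\varphi=\pm f^*$ on all $J[m]$.
\end{thm}

\begin{proof}
\emph{The closure of the graph.} Let $\Gamma_m\subset J\times J_X$ be the graph of $\varphi$ on $J[m]$. Let $A$ be the schematic closure of the union of the $\Gamma_m$. It is a subgroup scheme, and $A/A^0_{\rm red}$ is killed by some integer $e\geq 1$. Since $e:\Gamma_{em}\to\Gamma_m$ is faithfully flat, all $\Gamma_m$ lie in $A^0_{\rm red}$. So $A$ is an abelian variety.

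The two projections of $A$ correspond to pointed morphisms $a_Y:Y\to\hat A$ and $a_X:X\to\hat A$. The map $A[m]\to J[m]$ has a section for each $m$, so $\hat J\to\hat A$ is a closed immersion. The map $a_X$ is not constant because $\varphi\ne0$. We are thus in the situation of Section 3.

\smallskip
\emph{The map induced by $\alpha$.} Let $\mathbf B$ be the classifying stack of $\Pi$. The universal torsor of $Y$, and that of $X$ pushed out by $\alpha$, give morphisms $Y\to\mathbf B\leftarrow X$. Let $T$ be a subscheme of $\Gamma_m\cong J[m]$. For $Z=X,Y$, the bundle $\sL$ on $Z\times Z\times T$ is the pull-back of $\chi\boxtimes\chi^{-1}$ from $\mathbf B\times\mathbf B\times T$. Moreover $\sE_Z\otimes\sO_T$ is its second cohomology group relative to the diagonal. So pull-back gives maps
$$\sE_Y\otimes\sO_T\longleftarrow H^2(\mathbf B\times\mathbf B\times T,\ \mathbf B\times T;\ \chi\boxtimes\chi^{-1})\longrightarrow\sE_X\otimes\sO_T.$$
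The left one is bijective by Lemma \ref{cat}, 3) and the five lemma. We obtain
$$\tau_T:\sE_Y\otimes\sO_T\to\sE_X\otimes\sO_T.$$
These maps are functorial in $T$, and they commute with $\theta$ since Frobenius is functorial. On classes coming from $H^1(\Delta,\sO)$ they are given by $\alpha^*$.

We now pass to generic points. For a torsion point $z\in J(k)$ let $\Omega_z$ be the fraction field of $\hat\sO_{J,z}$. Every infinitesimal neighbourhood of $z$ lies in some $J[m]$. Hence the $\Gamma_m$ define a morphism $\Spec\hat\sO_{J,z}\to A$. Let $\eta_z\in A$ be the image of $\Spec\Omega_z$. A closed subvariety containing all $\eta_z$ contains all $\Gamma_m$, so the $\eta_z$ are dense. Therefore
$$\sR=\varinjlim_{U}\ \prod_{\eta_z\in U}\Omega_z\qquad(U\subset A\text{ open and non-empty})$$
is a non-zero algebra over $K=k(A)$. The maps $V^*:\Omega_{Vz}\to\Omega_z$ extend $\sigma$ to $\sR$. In the limit the $\tau_T$ yield an $\sR$-linear map
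\begin{equation}\label{tau}
\tau:E_Y\otimes_K\sR\to E_X\otimes_K\sR,\qquad \theta\circ\tau=\sigma^*\tau\circ\theta,
\end{equation}
which restricts to $\alpha^*$ on $H^1(Y,\sO)$.

Fix $n\ge\max(\dim E_X,\dim E_Y)$, and let $N$ be the finite group scheme $\ker(V^n:J\to J)$. It acts on $\sR$ by translation and fixes $\sigma^n(\sR)$. Through the graph of $\varphi$ it also acts on $A$ by translation. The inclusions $k(J)\subset K\subset\sR$ are $N$-equivariant.

\smallskip
\emph{The algebraic part of $\tau$.} Consider the $K$-vector space
$$S=\{(\xi,\lambda)\in(\sigma^{n*}E_X)^\vee\oplus(\sigma^{n*}E_Y)^\vee\ :\ \xi\circ\sigma^{n*}\tau=\lambda\},$$
and let $S_X$ and $S_Y$ be its projections. As $\sR\neq0$, the map $S\to S_X$ is bijective. By \eqref{tau}, $S$ is stable under the transpose of $\theta$. Hence $G=S_Y^\vee$ is a quotient of $\sigma^{n*}E_Y$ which embeds into the quotient $G'=S_X^\vee$ of $\sigma^{n*}E_X$, compatibly with $\theta$.

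The group $N$ acts on $\sigma^{n*}E_Z=E_Z\otimes_{K,\sigma^n}K$ through the second factor. In bases coming from $E_X$ and $E_Y$, the matrix of $\sigma^{n*}\tau$ has entries in $\sigma^n(\sR)$. So $S$ and $S_Y$ are $N$-stable.

We claim that $G$ is not nilpotent. By the choice of $n$ there is a Fitting decomposition
$$\sigma^{n*}E_Z=I_Z\oplus I'_Z,$$
where $I_Z$ is the image of $E_Z\to\sigma^{n*}E_Z$ and $I_Z'$ is the kernel of $\sigma^{n*}E_Z\to\sigma^{2n*}E_Z$. By \eqref{seq}, $I'_Z$ contains $\sigma^{n*}(H^1(Z,\sO)_\nil\otimes K)$. For $Z=Y$ this is an equality, by \eqref{raynaud}. By \eqref{tau}, $\sigma^{n*}\tau$ maps $I_Y$ into $I_X\otimes\sR$.

Choose a linear form $\xi$ on $\sigma^{n*}E_X$ which vanishes on $I_X$, takes values in $k$ on $H^1(X,\sO)_\nil$, and is non-zero on $\alpha^*H^1(Y,\sO)_\nil$. Then $\lambda=\xi\circ\sigma^{n*}\tau$ vanishes on $I_Y$. On $H^1(Y,\sO)_\nil$ it is non-zero with values in $k$. Consequently $\lambda$ is a non-zero form defined over the subfield $k(J)$ of $K$, and $\lambda\in S_Y$.

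Suppose that $G$ is nilpotent. Then $\theta^n=0$ on $G$, which means that every element of $S_Y$ vanishes on $I_Y$. So restriction to $I'_Y$ is injective on $S_Y$. It is $N$-equivariant, and $\lambda|_{I'_Y}$ is invariant. Hence $\lambda$ is invariant. Since $k(J)^N=\sigma^n(k(J))$, we get $\lambda=\sigma^{n*}\lambda_0$ for a non-zero form $\lambda_0$ on $E_Y$ defined over $k(J)$. Then $I_Y\subset\sigma^{n*}\ker\lambda_0$, contradicting Lemma \ref{roots}, 2). This proves the claim, and Proposition \ref{support} gives
$$\Sigma_X=\Sigma_Y.$$

\smallskip
\emph{The morphism.} Let $k'=k(X)$ and let $c\in X(k')$ be the generic point. The non-constant map $a_X-a_X(c)$ sends $X_{k'}$ into $\Sigma_Y$. By Lemma \ref{diff} it lifts to $Y\times Y$. Thus
$$a_X-a_X(c)=a_Y\circ u-a_Y\circ v$$
for two morphisms $u,v:X_{k'}\to Y_{k'}$. A non-constant morphism $u$ has no infinitesimal deformations, as $H^0(u^*\omega_Y^{-1})=0$, so it is defined over $k$. If both $u$ and $v$ were non-constant, $a_X(c)$ would be a $k$-point, which is false. So exactly one of them is non-constant. Call it $f$. Then $a_X=\pm a_Y\circ f$ up to a translation. Dually, $A\to J_X$ is the composite of $A\to J$ with $\pm f^*$. Restricting to $\Gamma_m$ finishes the proof.
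\end{proof}

\begin{proof}[Proof of Theorem \ref{etale}]
A cyclic cover of $Y$ of odd prime degree different from $p$ is not hyperelliptic. Indeed, a generator of its group would otherwise fix a point of the canonical image $\mathbb P^1$, and hence the points above it. A curve dominating a non-hyperelliptic curve of genus $\geq 2$ is not hyperelliptic. By Lemma \ref{nondeg}, Theorem \ref{jac} therefore applies to $\alpha'$ for all large $Y'$. It gives $h':X'\to Y'$ with $\varphi'=\pm h'^*$.

Let $\gamma\in{\rm Gal}(X'/X)\subset{\rm Gal}(Y'/Y)$. It acts on torsion line bundles as conjugation acts on characters, so $\varphi'$ commutes with $\gamma$ on torsion points. These are dense, so $(h'\gamma)^*=(\gamma h')^*$. By Lemma \ref{diff}, 2), $h'$ is equivariant. Hence it descends to $f:X\to Y$, and the ${\rm Gal}(Y'/Y)$-torsor $f^*Y'$ is the one defined by $\alpha$.

The map $f$ does not depend on $Y'$. For if $Y''$ is a larger cover, then $h''$ descends to $h_1:X'\to Y'$. The maps $\varphi'$ and $\varphi''$ are compatible with pull-back, and $J_{X'}\to J_{X''}$ has finite kernel. So $h_1^*=\pm h'^*$, whence $h_1=h'$.

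Thus $\alpha$ and $f_*$ are conjugate in each finite \'etale quotient, and 1) follows by compactness. Now 1) implies $\varphi'=f'^*$ on the points of order prime to $p$. By Theorem \ref{jac}, $\varphi'$ is the restriction of a homomorphism of abelian varieties. By density this homomorphism is $f'^*$, which proves 2).
\end{proof}

\section{A non-degenerate homomorphism is geometric on the local part}

We keep $\alpha$ and $f$ as in Theorem \ref{etale}, and prove the following.

\begin{thm}\label{local}
One has $\alpha=f_*$.
\end{thm}

Call $W\in\sC^\tr(Y)$ \emph{good} if $\alpha$ and $f_*$ define the same action of $\pi^N(X)$ on $W_y$. Good bundles are closed under sums, tensor products, duals, subquotients and $F^*$. By Theorem \ref{etale}, 1), the two maps agree on $\pi^N(X)_{\rm red}$. So goodness only depends on the two actions of $\pi^N(X)^0$, and it can be tested on any cover.

Let $\sT_r$ be the class of bundles having a filtration with $r$ homogeneous graded pieces supported in $J[p^\infty](k)$. On all large covers, a given virtually triangular bundle belongs to some $\sT_r$. Replacing $Y$ by such a cover, we may assume that $Y$ is not hyperelliptic and that $\varphi=f^*$, and we have to show that the bundles in $\sT_r$ are good.

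Since $\varphi=f^*$, the bundles $\iota^*H(\sO_{J[m]})$ are good. Hence \emph{all homogeneous bundles supported at torsion points are good}.

For a successive extension $D$ of line bundles of degree $0$ on $Y$, put
$$Z(D)=H^1(X,(f^*D)(-x)).$$
This is an exact functor with a Frobenius map $F:Z(D)\to Z(F^*D)$. It makes sense over any extension field of $k$. It classifies extensions of $\sO_X$ by $f^*D$ together with a splitting at $x$. So for $D$ good, the space of $1$-cocycles of $\pi^N(X)$ in $D_y$ embeds into $Z(D)$.

Let $W_1\subset W_2\subset W$ be objects of $\sC^\tr(Y)$, with $W_2$ and $W/W_1$ good. The two actions on $W_y$ then differ by a cocycle, the \emph{defect}
$$\partial(W)\in Z\big((W/W_2)^\vee\otimes W_1\big).$$
It vanishes if and only if $W$ is good, and $\partial(F^*W)=F\partial(W)$. By Lemma \ref{cat}, 1), it is killed by a power of $F$. The next lemma bounds this power.

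\begin{lem}\label{bound}
There are an integer $\nu\geq1$ and a dense open set $U=-U\subset J$ with the following properties. The map $F^\nu$ kills $H^1(X,\sO)_\nil$. Call a homogeneous bundle over a field $k'\supset k$ \emph{general} if $V^e$ maps its support into $U$ for all $e\ge0$. If $D$ has a filtration with $r$ general homogeneous pieces, then $F^{r\nu}$ kills every $F$-nilpotent element of $Z(D)$.
\end{lem}

\begin{proof}
The spaces $Z(P)$, for $P\in J$, are the fibers of a vector bundle $\sZ$ on $J$ with a Frobenius map $\theta:\sZ\to V^*\sZ$. Take $\nu\ge\dim H^1(X,\sO)$ such that $\theta^\nu$ and $\theta^{\nu+1}$ have the same generic rank. Take $U=-U$ on which their cokernels are locally free. For $\sF$ supported in $U$, the maps $\theta^\nu\otimes1$ and $\theta^{\nu+1}\otimes1$ then have the same kernel on $\sZ\otimes\sF=Z(\iota^*H(\sF))$.

Let $D$ be general homogeneous and let $c\in Z(D)$ satisfy $F^mc=0$ with $m>\nu$. Applying the above to $F^{m-\nu-1}c$ gives $F^{m-1}c=0$. This settles the case $r=1$. The general case follows by exactness of $Z$.
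\end{proof}

Frobenius roots are constructed as follows.

\begin{lem}\label{lift}
Let $Q,D,D'$ be in $\sC^\tr(Y)$ and let $D'\to F^n_*D$ be surjective. Let $W$ be an extension of a subquotient of $F^{n*}Q$ by $D$. Then $W$ is a subquotient of $F^{n*}Q'$ for some extension $Q'$ of $Q$ by $D'$.
\end{lem}

\begin{proof}
Since $H^1$ is right exact on a curve, $W$ is a subquotient of an extension $W'$ of $F^{n*}Q$ by $D$. The class of $W'$ lies in $H^1(F^{n*}Q^\vee\otimes D)=H^1(Q^\vee\otimes F^n_*D)$. Lift it to $H^1(Q^\vee\otimes D')$, and let $Q'$ be the resulting extension. Then $W'$ is the push-out of $F^{n*}Q'$ along the surjection $F^{n*}D'\to D$.
\end{proof}

\begin{prop}\label{unip}
Unipotent bundles are good.
\end{prop}

\begin{proof}
Let $W$ be unipotent of rank $r$, and put $n=2r\nu$. We first choose non-zero points $M_1,\dots,M_r\in J(k)$ of order prime to $p$ such that
\begin{equation}\label{generic}
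p^eM_j+J[p^n](k)\subset U,\qquad p^e(M_i-M_j)+J[p^n](k)\subset U
\end{equation}
for all $e\ge0$ and $i\ne j$. This is possible by a counting argument of Raynaud \cite[\S4.3]{R1}. The conditions for $e=0$ define a dense open subset of $J^r$. Let $s=\dim J^r$ and let $l\neq p$ be a large prime. By B\'ezout's theorem the complement contains $O(l^{2s-2})$ points of order $l$. There are more than $l^{2s-1}$ subgroups of order $l$. So one of them has all its non-zero points in the open set, and we take $(M_1,\dots,M_r)$ to be a generator.

Fix $j$, and put $b=p^nM_j$ and $T=V^{-n}(b)$. With the notation of Lemma \ref{roots}, let
$$\sU_j=R^1\pr_{2*}(\sL_b(-\Delta)),\qquad\sU'_j=R^1\pr_{2*}(\sL_T(-\Delta)).$$
As $b\ne0$ and $0\notin T$, restriction to $\Delta$ gives exact sequences
\begin{gather*}
0\to\sO_Y\to\sU_j\to H^1(Y,\iota^*\sP_b)\otimes\iota^*\sP_b^{-1}\to0,\\
0\to\sO_Y\otimes\sO(T)\to\sU'_j\to H_j\to0,
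\end{gather*}
where $H_j$ is homogeneous with support $-M_j+J[p^n](k)$. The cokernel of the map in Lemma \ref{roots}, 1) is supported on $\Delta$, which is finite over $Y$. So that map induces a surjection $\sU'_j\to F^n_*\sU_j$.

An extension by $\sO_Y$ embeds into an extension by $\sU_j$. Applying Lemma \ref{lift} $r$ times, we see that $W$ is a subquotient of $F^{n*}Q$, where $Q$ is a successive extension of $\sU'_1,\dots,\sU'_r$. Thus $Q$ has a filtration with $2r$ good graded pieces. By \eqref{generic}, the Hom bundle between two different pieces is either trivial or general homogeneous.

For any $Q$ having such a filtration with $t$ pieces, $F^{(t-1)\nu*}Q$ is good. This is clear for $t=1$. For $t\ge2$, apply the induction hypothesis to the subbundle and to the quotient with $t-1$ pieces. It shows that the defect of $F^{(t-2)\nu*}Q$ is defined, with values in the Hom bundle between the extreme pieces. By Lemma \ref{bound} this defect is killed by $F^\nu$. Taking $t=2r$, we find that $F^{n*}Q$ is good, and so is $W$.
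\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We argue by induction on $r$. The bundles in $\sT_1$ are good. Assume that those in $\sT_r$ are good. For $D\in\sT_r$ define
$$\delta_D:H^1(Y,D)=H^1(\Pi,D_y)\to Z(D),\qquad[c]\mapsto c\circ\alpha-c\circ f_*.$$
This is well defined because $D$ is good. It is natural in $D$ and commutes with $F$. It sends an extension to its defect, so by Proposition \ref{unip} it vanishes if $D$ is unipotent.

We claim that $F^{r\nu}\circ\delta_D=0$. Let $R=\hat\sO_{J,0}$, with maximal ideal $\mathfrak m$. The bundles $D_i=D\otimes\iota^*H(R/\mathfrak m^i)$ lie in $\sT_r$. The limit of the $\delta_{D_i}$ is an $R$-linear map
$$\hat\delta:H^1(Y_R,D\otimes\sP)\to H^1(X_R,f^*(D\otimes\sP)(-x)),$$
which reduces to $\delta_D$ modulo $\mathfrak m$. Choose $m$ such that $F^{m*}D$ is unipotent. Then all $F^{m*}D_i$ are unipotent, so $F^m\circ\hat\delta=0$. Over the fraction field of $R$, the bundle $D\otimes\sP$ has $r$ homogeneous pieces. Their supports lie over the generic point of $J$, so they are general. By Lemma \ref{bound}, $F^{r\nu}\circ\hat\delta$ vanishes over the fraction field. Its target is a free $R$-module, so it vanishes, and the claim follows.

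A bundle $Q\in\sT_{r+1}$ is an extension of some $H\in\sT_1$ by some $Q_1\in\sT_r$. Its defect is a value of $\delta_D$ for $D=H^\vee\otimes Q_1\in\sT_r$. Hence $F^{n*}Q$ is good for $n=r\nu$ and \emph{every} $Q\in\sT_{r+1}$.

Finally, by \eqref{mukai} each bundle $\iota^*H(\sF)$ in $\sT_1$ admits a surjection
$$\iota^*H(V^{n*}\sF)\cong\iota^*F^n_*H(\sF)\to F^n_*\iota^*H(\sF),$$
whose source is again in $\sT_1$. By Lemma \ref{lift}, every $W\in\sT_{r+1}$ is a subquotient of $F^{n*}Q$ for some $Q\in\sT_{r+1}$. So $W$ is good.
\end{proof}

\section{Open homomorphisms correspond to separable morphisms}

We now allow $X$ to have any dimension and prove the main theorem.

\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a smooth projective connected variety and $Y$ a smooth projective connected curve of genus $\ge2$ over $k$.
\begin{itemize}
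\item[1)] Every non-degenerate homomorphism $\alpha:\pi^N(X,x)\to\pi^\tr(Y,y)$ is conjugate to $f_*$ for a unique non-constant morphism $f:X\to Y$.
\item[2)] For $f$ non-constant, $f_*$ is open if and only if $f$ is separable. This holds both with target $\pi^\tr(Y,y)$ and with target $\pi^N(Y,y)$.
\end{itemize}
In particular the map \eqref{bij} is bijective.
\end{thm}

\begin{proof}
1) A non-trivial automorphism of $Y$ acts non-trivially on $J$. So no non-zero translation of $\hat J$ preserves $\iota(Y)$, and a non-constant $f$ is determined by $f^*:J\to\Pic(X)$. By density of the torsion points, $f^*$ is determined by the conjugacy class of $f_*$. This proves uniqueness. If $X$ is a curve, existence follows from Theorems \ref{etale} and \ref{local}.

Let $\dim X\ge2$. By \cite[Theorem 1.1]{BH}, the map $\pi^N(D)\to\pi^N(X)$ is faithfully flat for every smooth divisor $D$ in a sufficiently high multiple of an ample linear system. By Bertini's theorem and induction, every finite subset of $X(k)$ lies on a curve $C\ni x$ for which $\pi^N(C)\to\pi^N(X)$ is faithfully flat. The restriction of $\alpha$ to such a $C$ is non-degenerate, so it comes from a morphism $f_C:C\to Y$.

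Put $J_X=\Pic^0(X)_{\rm red}$. The map $J_X\to J_C$ is a closed immersion. Indeed, a finite subgroup scheme of its kernel gives a family of characters of $\pi^N(X)$ which is trivial on $\pi^N(C)$, hence trivial. The torsion of $J(k)$ is divisible and the N\'eron--Severi group of $X$ is finitely generated, so $\varphi$ maps this torsion into $J_X(k)$. By density, $f_C^*$ factors through a homomorphism $J\to J_X$. This homomorphism agrees with $\varphi$ on torsion points, so it is independent of $C$.

Let $a:X\to\hat J$ be the corresponding morphism. On each $C$ it is a translate of $\iota\circ f_C$. So every finite subset of $a(X)$ lies on a translate of $\iota(Y)$. Since $\hat J$ is noetherian, $a(X)$ lies on a single translate. This defines $f:X\to Y$ with $f|_C=f_C$. As $\pi^N(C)\to\pi^N(X)$ is faithfully flat, $\alpha$ is conjugate to $f_*$.

2) Suppose $f_*$ is open. Then a lift $f':X'\to Y'$ to suitable covers induces a surjection onto $\pi^\tr(Y')$. If $f$ were inseparable, $f'$ would factor through the Frobenius of $Y'$. The non-trivial family of characters parametrized by $\ker V\subset\Pic^0(Y')$ would then become trivial on $X'$, a contradiction.

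The converse is known (compare \cite{BP}), and we recall the argument. By restricting to a curve on which $f$ is separable, we may assume that $X$ is a curve. We may also assume that $f$ factors through no non-trivial \'etale cover of $Y$. On the Galois closure of $f$, the algebra $f_*\sO_X$ embeds into a product of copies of $\sO$. So its subsheaves have degree $\le0$, and those of degree $0$ become constant subbundles there. The largest subsheaf of degree $0$ is therefore a subalgebra. Its discriminant is a non-zero section of a line bundle of degree $0$, so it is \'etale, and hence equal to $\sO_Y$. It follows that $H^0(X,f^*W)=H^0(Y,W)$ for all $W\in\sC^N(Y)$. Applied to the regular representations of the finite quotients, this shows that $\pi^N(X)\to\pi^N(Y)$ is faithfully flat.

The last assertion follows from 1), 2) and Lemma \ref{nondeg}.
\end{proof}

\begin{cor}\label{cor}
Let $X$ and $Y$ be as in Theorem \ref{main}.
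\begin{itemize}
\item[1)] There is a separable dominant morphism $X\to Y$ if and only if there is an open homomorphism $\pi^N(X,x)\to\pi^N(Y,y)$.
\item[2)] If $X$ is a curve of genus $\geq 2$, the isomorphisms $X\to Y$ correspond bijectively to the conjugacy classes of isomorphisms $\pi^\tr(X,x)\to\pi^\tr(Y,y)$.
\end{itemize}
\end{cor}

\begin{proof}
For 1), compose with $\pi^N(Y)\to\pi^\tr(Y)$. For 2), apply Theorem \ref{main} to an isomorphism and to its inverse. By uniqueness, the two morphisms obtained are inverse to each other.
\end{proof}

\begin{rmks}\label{final}
1) Corollary \ref{cor}, 1) fails for $\pi_1$. Let $X$ be a geometric generic curve of genus $4$. By specialization to a totally degenerate stable curve, $\pi_1(X)$ surjects onto the free profinite group of rank $4$. It therefore surjects onto $\pi_1(Y)$ for every $Y$ of genus $2$. But the Jacobian of $X$ is simple, so $X$ dominates no such $Y$.

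2) An open homomorphism $\alpha:\pi^N(X)\to\pi^N(Y)$ determines a unique $f$, and after conjugation $\alpha$ and $f_*$ agree on every virtually triangular bundle. We have not proved that they agree on the other essentially finite bundles. The method of Section 5 would require, for those bundles too, Frobenius roots of arbitrary depth on which a fixed power of $F$ kills the difference.
\end{rmks}

\begin{appendix}
\section{Cartier crystals and the Fourier--Mukai transform}

We collect here what is used in Section 3. Let $A$ be an abelian variety over $k$. A \emph{Cartier module} on $\hat A$ is a coherent sheaf $\sM$ with a map $F_*\sM\to\sM$. A \emph{$V$-module} on $A$ is a coherent sheaf $\sE$ with a map $\theta:\sE\to V^*\sE$. Either is \emph{nilpotent} if an iterate of its structure map is zero. The quotients of these two abelian categories by their nilpotent objects are the categories of \emph{Cartier crystals} and of \emph{$V$-crystals}.

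Let $\mathbb D$ be Grothendieck duality on $\hat A$, and put $\FM(\sM)=R\pr_{A*}(\sP\otimes\mathbb D\sM)$. For a sheaf $\sM$ this complex lies in degrees $\le0$. One has $\FM\circ F_*\cong V^*\circ\FM$, so $\mathcal H^0\FM$ takes Cartier modules to $V$-modules.

\begin{thm}[{\cite[Theorem 3.2.1]{Ba}}]\label{FM}
The functor $\mathcal H^0\FM$ induces an anti-equivalence between the abelian categories of Cartier crystals on $\hat A$ and of $V$-crystals on $A$.
\end{thm}

This theorem of Baudin builds on results of Hacon and Patakfalvi (\cite[Corollary 3.1.4]{HP1}, \cite[Theorem 5.2]{HP2}).

\begin{lem}\label{ident}
In the notation of Section 3, $\mathcal H^0\FM$ takes the inclusion of Cartier modules $d_{Z*}\omega_{Z\times Z}\subset d_{Z*}(\omega_{Z\times Z}(\Delta))$ to the surjection $\sE_Z\to R^2\pr_{A*}\sL$.
\end{lem}

\begin{proof}
By duality, $\FM(Rd_{Z*}(\omega_{Z\times Z}(\Delta)))=R\pr_{A*}(\sL(-\Delta))[2]$, and the Cartier operator corresponds to the Frobenius of $\sO(-\Delta)$. The higher direct images $R^id_{Z*}$ contribute only to degrees $\le-i$, so they do not affect $\mathcal H^0$. The same applies without $\Delta$.
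\end{proof}
\end{appendix}

\end{document}
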